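\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\def\ffrac#1#2{{\textstyle\frac{#1}{#2}}}
\def\HH{{\mathcal H}}\def\RR{{\mathbb R}}\def\Iso{\operatorname{Iso}}
\def\ii{{\mathbf i}}\def\jj{{\mathbf j}}\def\kk{{\mathbf k}}
\makeatletter
\renewcommand{\theequation}{\thesection.\alph{equation}}
\@addtoreset{equation}{section}
\makeatother
\begin{document}
\title[Isometries of simply connected manifolds]
{Complete simply connected pseudo-Riemannian manifolds with isometries of positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Gromov proved that the isometry group of a closed simply connected real analytic pseudo-Riemannian manifold has finitely many components and compact orbits, and that every Killing flow moves points along tori. We show that all three conclusions fail for smooth metrics. The examples are complete metrics on products of $3$-spheres. They have, respectively, non-closed isometry orbits, an isometry of infinite order on homology, and a Killing flow of positive entropy.
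\end{abstract}
\maketitle

\section{Introduction}
Let $(M,g)$ be a closed connected pseudo-Riemannian manifold of signature $(p,q)$; we call $p$ the {\it index}. The isometry group $\Iso(M,g)$ is a Lie group with countably many components, and its Lie algebra consists of the Killing vector fields. It is compact if $p=0$. In the indefinite setting, isometries can be chaotic. A hyperbolic automorphism of the $2$-torus preserves a Lorentzian metric, and so does the geodesic flow of a closed hyperbolic surface. Both examples have infinite fundamental group. For analytic metrics this is unavoidable:

\begin{theorem}\label{thm-1.1}
{\bf (Gromov \cite{G88}; see also \cite{DG91})} Let $(M,g)$ be closed, simply connected and real analytic. Then:
\begin{enumerate}
\item $\Iso(M,g)$ has finitely many connected components.
\item The orbits of $\Iso(M,g)$ are compact.
\item A maximal connected abelian subgroup of $\Iso(M,g)$ has the same orbits as its maximal torus. In particular, every Killing flow has zero topological entropy.
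\end{enumerate}\end{theorem}

\begin{theorem}\label{thm-1.2}
{\bf (D'Ambra \cite{D88})}
\begin{enumerate}
\item A closed simply connected analytic Lorentzian manifold has compact isometry group.
\item There is an analytic metric of signature $(2,7)$ on $S^3\times S^3\times S^3$ whose isometry group is not compact.
\end{enumerate}\end{theorem}

Analyticity is used to extend local Killing fields to global ones, as in Nomizu \cite{N60}. Whether it can be dropped has remained an open problem, best known in the Lorentzian case. For smooth metrics, Gromov's description of the orbits of local isometries holds on a dense open set; see \cite{P16}. Results on smooth Lorentzian metrics in dimension $3$, and in the presence of a somewhere timelike Killing field, are in \cite{F20,PZ14}. We know of no earlier proof or counterexample for the smooth version of Theorem \ref{thm-1.1}. In this paper we show that each of its three assertions is false for smooth metrics, even for complete ones.

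Our completeness proofs follow the recursive pattern of Gilkey and Nik\v cevi\'c \cite{GN04}. They pair a block of coordinates with totally null directions, so that the geodesic equations can be solved recursively. Arbitrary smooth functions can then be put into the metric without loss of completeness, and they use such functions to destroy local homogeneity. Our construction borrows the mechanism of Theorem \ref{thm-1.2} (2): a shear along a family of tori is an isometry if the base is paired with null directions in the tori. We use the arbitrary functions in such a pairing to switch local symmetries on and off.

We specify a metric $g$ by its {\it Hamiltonian} $\HH(\alpha):=\frac12g^{-1}(\alpha,\alpha)$ on $T^*M$. The {\it momentum} of a vector field $Y$ is the function $p_Y(\alpha):=\alpha(Y)$. The Poisson bracket satisfies $\{p_Y,u\}=Yu$ and $\{p_Y,p_Z\}=p_{[Y,Z]}$. The geodesic flow is given by $\dot F=\{\HH,F\}$, and $Y$ is Killing if and only if $\{\HH,p_Y\}=0$.

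We regard $S^3$ as the group of unit quaternions. On $K=(S^3)^k$, a covector $\alpha$ at $q$ determines $\nu\in(\operatorname{Im}\mathbb H)^k$ by $\langle\nu,a\rangle=\alpha(aq)$. The function $|\nu|^2$ Poisson commutes with all components of $\nu$. The $\ii$-components of $\nu$ commute with each other; they are the momenta of the circle actions $q_j\mapsto e^{\ii t}q_j$.

\subsection{Signature $(2,7)$}\label{sect-1.1}
On $S^3$, let $Y_1(b)=b\jj$, $Y_2(b)=b\kk$ and $Y_3(b)=b\ii$, with momenta $\eta_1,\eta_2,\eta_3$. Write the Hopf map as $b\ii\bar b=s_1\ii+s_2\jj+s_3\kk$; its fibers are tangent to $Y_3$. Fix a smooth function $\zeta:[-1,1]\to[0,\pi]$ with
$$\zeta=0\text{ on }[-1,-\ffrac12],\qquad\zeta'>0\text{ on }(-\ffrac12,\ffrac12),\qquad\zeta=\pi\text{ on }[\ffrac12,1]\,.$$
The map $f=(f_1,f_2,f_3):=(s_2,s_3,\zeta(s_1))$ is an immersion of $S^2$ in $\RR^3$. We also regard it as a function on $S^3$.

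Let $M_1:=S^3\times(S^3)^2$, with points $(b,q_2,q_3)$. The torus $T^3$ acts freely by
$$(b,q_2,q_3)\mapsto(be^{\ii t_1},e^{\ii t_2}q_2,e^{\ii t_3}q_3)\,.$$
Let $\xi_1,\xi_2,\xi_3$ be the generators and $m_1,m_2,m_3$ their momenta, so $m_1=\eta_3$. Let $T^2$ be the subgroup $t_3=0$. Define $g_1$ and $\phi_1$ by
\begin{gather*}
\HH_1:=\eta_1\mu_2-\eta_2\mu_1+\ffrac12\eta_3^2+\ffrac12|\nu|^2,\qquad\mu_a:=\textstyle\sum_j(Y_af_j)m_j,\\
\phi_1(b,q_2,q_3):=(be^{\ii f_1(b)},e^{\ii f_2(b)}q_2,e^{\ii f_3(b)}q_3)\,.
\end{gather*}
If $\zeta$ were linear, this would be an analytic example of D'Ambra's type.

\begin{theorem}\label{thm-1.3}\
\begin{enumerate}
\item The metric $g_1$ has signature $(2,7)$. It is preserved by $T^3$ and by $\phi_1$.
\item Every metric conformal to $g_1$ is complete.
\item There is $w\in C^\infty(M_1)$ such that, for all but finitely many $t\in\RR$, the group $I:=\Iso(M_1,e^{2tw}g_1)$ has the following properties:
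\begin{enumerate}
\item $I$ contains $\phi_1$, and its identity component is $T^2$.
\item $\phi_1$ has infinite order in $I/T^2$.
\item The $I$-orbit of a point where $f_3/\pi$ is irrational is not closed.
\end{enumerate}\end{enumerate}\end{theorem}

\subsection{Signature $(2,10)$}\label{sect-1.2}
In the second family, the components of the isometry group are distinguished by homology. Write $b=b_0+b_1\jj$ with $b_0,b_1\in\mathbb C$, so that $s_1=|b_0|^2-|b_1|^2$. The coordinates $(s_1,\arg b_0,\arg b_1)$ identify $\{|s_1|<1\}\subset S^3$ with the product of $(-1,1)$ and a $2$-torus. Let $u:\{|s_1|<1\}\to S^2\subset\operatorname{Im}\mathbb H$ be the projection to this torus followed by a smooth map of degree $1$. Let $\chi=\chi(s_1)$ be smooth, equal to $1$ for $|s_1|\le\frac12$ and to $0$ near $s_1=\pm1$. Put
$$\Theta:=(e^{\ii f_1},e^{\ii f_2},e^{f_3u}),\qquad A:=(0,0,-\ffrac12\chi\,u\,du),\qquad Z:=(\ii\,df_1,\ii\,df_2,u\,df_3)\,.$$
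For $|s_1|\ge\frac12$ we have $e^{f_3u}=\pm1$ and $df_3=0$. Hence $\Theta$ is a smooth map from all of $S^3$ to $(S^3)^3$, and $A$ and $Z$ are smooth $1$-forms on $S^3$ with values in $(\operatorname{Im}\mathbb H)^3$. On $M_2:=S^3\times(S^3)^3$, define $g_2$ and $\phi_2$ by
\begin{gather*}
\theta_a:=\eta_a-\langle\nu,A(Y_a)\rangle,\qquad\mu_a:=\langle\nu,Z(Y_a)\rangle,\\
\HH_2:=\theta_1\mu_2-\theta_2\mu_1+\ffrac12\theta_3^2+\ffrac12|\nu|^2,\qquad\phi_2(b,q):=(b,\Theta(b)q)\,.
\end{gather*}

\begin{theorem}\label{thm-1.4}\
\begin{enumerate}
\item The metric $g_2$ has signature $(2,10)$. It is preserved by $\phi_2$.
\item Every metric conformal to $g_2$ is complete.
\item $\phi_2$ acts with infinite order on $H_3(M_2;\mathbb Z)$. Thus $\Iso(M_2,g_2)$ has infinitely many components, and no diffeomorphism homotopic to $\phi_2$ preserves an analytic pseudo-Riemannian metric.
\end{enumerate}\end{theorem}

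\subsection{Killing flows of positive entropy}\label{sect-1.3}
The third family places a prescribed homogeneous flow inside a simply connected manifold. Let $G$ be a connected Lie group of dimension $d$ with a bi-invariant pseudo-Riemannian metric, let $\Gamma$ be a cocompact lattice, and let $N:=\Gamma\backslash G$. Multiplying by a circle if necessary, we assume that $d$ is even. Let $E_1,\dots,E_d$ be a left-invariant orthonormal frame, with signs $\epsilon_a=\pm1$, and let $V$ be any left-invariant vector field. All these fields descend to Killing fields on $N$.

Let $B$ be a closed connected parallelizable manifold of even dimension $n>2d$, and put $r:=n-d$. By Lemma \ref{lem-2.2} below, $B$ contains $\RR^r\times N$ as an open set and has a global frame $(D_1,\dots,D_r,E_1,\dots,E_d)$ which is the product frame $(\partial_{x_j},E_a)$ for $|x|\le9$. Let $p_j$ and $e_a$ be the momenta of $D_j$ and $E_a$, and let $v$ be the momentum of $V$ on $\RR^r\times N$.

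Put $\rho:=|x|$ on $\RR^r\times N$ and $\rho:=\infty$ elsewhere. Let $\sigma_c$ be a smooth function of $\rho$ which is $0$ for $\rho\le c$, is $1$ for $\rho\ge c+1$, and lies in $(0,1)$ otherwise. Put $\vartheta:=\frac\pi2\sigma_3$. Fix an embedding $\psi:B\to\RR^l$, and set
$$K:=(S^3)^{r+d+l},\qquad M_3:=B\times K\,.$$
Let $m=(m',m'',m''')\in\RR^r\times\RR^d\times\RR^l$ be the $\ii$-components of $\nu$, and let $\Psi:=\langle\psi,m'''\rangle$. Define a vector field $X$ by its momentum
$$J:=(1-\sigma_1)v+(1-\sigma_8)\langle x,m'\rangle+\sigma_6\Psi\,.$$
Put $\mu_j:=\{p_j,J\}$, and define $g_3$ by
\begin{align*}
\HH_3&:=\textstyle\sum_{j=1}^{r/2}(p_{2j-1}\mu_{2j}-p_{2j}\mu_{2j-1})+h+\ffrac12(|\nu|^2-|m|^2),\\
h&:=\ffrac12\cos\vartheta\textstyle\sum_a\epsilon_a\{e_a^2-(m_a'')^2\}+(\sin\vartheta-\sigma_4)\sum_ae_am_a''+\ffrac12|m'''|^2\\
&\qquad+\sigma_4\big\{\textstyle\sum_{a=1}^{d/2}(e_{2a-1}E_{2a}\Psi-e_{2a}E_{2a-1}\Psi)+\ffrac12|m'|^2+\ffrac12|m''|^2\big\}\,.
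\end{align*}
These formulas are best read from the inside out. First the flow of $V$ is switched off. Next the metric of $N$ is traded for a null pairing with circle directions in $K$. Finally a shear by $\psi$ is switched on. From then on the metric uses only the frame and the embedding of $B$, so the fundamental group of $N$ need not survive in $B$.

\begin{theorem}\label{thm-1.5}\
\begin{enumerate}
\item The metric $g_3$ has index $n$, and $X$ is a Killing field.
\item The metric $g_3$ is complete.
\item The open set $\{|x|<1\}\times N\times K$ is invariant under the flow of $X$, and the flow there projects to the flow of $V$ on $N$.
\item In particular, $(S^3)^{32}$ has a complete smooth metric of signature $(12,84)$ with a Killing flow of positive topological entropy. The entropy with respect to the volume measure is also positive.
\end{enumerate}\end{theorem}

We have not tried to minimize dimensions. Products with round spheres of either sign carry Theorems \ref{thm-1.4} (3) and \ref{thm-1.5} (4) to further signatures. Our construction needs a null $2$-plane, so it does not decide the Lorentzian case.

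The paper is organized by property. Section \ref{sect-2} contains the signature and invariance computations, which give Assertion (1) of Theorems \ref{thm-1.3}--\ref{thm-1.5}. Completeness is proved in Section \ref{sect-3}. In Section \ref{sect-4} we find the Killing fields for the first family, and in Section \ref{sect-5} we treat homology and entropy. Theorem \ref{thm-1.1} is used only for the last clause of Theorem \ref{thm-1.4}.

\section{Signatures and isometries}\label{sect-2}
We begin with two elementary facts.

\begin{lemma}\label{lem-2.1}
Let $U_1,U_2$ be real vector spaces, let $\Lambda:U_2\to U_1^*$ be onto, and let $\kappa$ be a quadratic form on $U_2$ which is positive definite on $\ker\Lambda$. Then the form $(y,z)\mapsto\langle\Lambda z,y\rangle+\kappa(z)$ on $U_1\oplus U_2$ is non-degenerate of index $\dim U_1$.
\end{lemma}

\begin{proof} Use $\Lambda z$ and the component $z_0\in\ker\Lambda$ in some splitting as coordinates on $U_2$. Then $\kappa(z)=\kappa(z_0)+\langle\Lambda z,Lz\rangle$ for a linear map $L:U_2\to U_1$. Replacing $y$ by $y+Lz$ turns the form into the sum of a neutral form and $\kappa(z_0)$.
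\end{proof}

\begin{lemma}\label{lem-2.2}
Let $N$ and $B$ be as in Section \ref{sect-1.3}. There is an open embedding $\RR^r\times N\subset B$ such that the restriction of the frame $(\partial_{x_j},E_a)$ to $\{|x|\le9\}\times N$ extends to a frame of $B$.
\end{lemma}

\begin{proof} Embed $N$ in $B$ and fix a trivialization of $TB$. Then $(E_a)$ is a map from $N$ to the space of independent $d$-tuples in $\RR^n$. This space is $(n-d-1)$-connected and $d\le n-d-1$, so the map is null-homotopic. By the covering homotopy property, it lifts to a smooth null-homotopic map $N\to GL_n(\RR)$. The other $r$ columns of the lift frame a normal bundle of $N$. Choose a tubular neighborhood $\RR^r\times N$ in which the $\partial_{x_j}$ equal these columns along $N$. The product frame is then a null-homotopic map $\RR^r\times N\to GL_n(\RR)$. Deform it to a constant over $9\le|x|\le10$ and extend by that constant.
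\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-1.3} (1)]
The fields $Y_1,Y_2$ project to a basis of each tangent plane of $S^2$, and $f$ is an immersion. Hence $\mu_1,\mu_2$ are independent linear forms in $(\eta_3,\nu)$. Lemma \ref{lem-2.1} gives the signature.

Clearly $m_2$ and $m_3$ commute with $\HH_1$. Since $[Y_3,Y_1]=2Y_2$, $[Y_3,Y_2]=-2Y_1$ and $Y_3f=0$, we have
$$\{m_1,\eta_1\}=2\eta_2,\quad\{m_1,\eta_2\}=-2\eta_1,\quad\{m_1,\mu_1\}=2\mu_2,\quad\{m_1,\mu_2\}=-2\mu_1\,.$$
So $m_1$ commutes with $\HH_1$ as well, and $T^3$ acts isometrically. Next,
\begin{equation}\label{eqn-2.a}
\{\HH_1,f_j\}=\mu_2Y_1f_j-\mu_1Y_2f_j\,.
\end{equation}
Thus $\{\HH_1,\sum f_jm_j\}=\mu_2\mu_1-\mu_1\mu_2=0$, and
\begin{equation}\label{eqn-2.b}
S:=f_1\xi_1+f_2\xi_2+f_3\xi_3
\end{equation}
is Killing. Its time one map is $\phi_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-1.4} (1)]
We have $|Z(Y)|=|df(Y)|$ for every $Y$. So $\mu_1,\mu_2$ are independent linear forms in $\nu$, and $\mu_3=0$. Lemma \ref{lem-2.1}, in the coordinates $(\theta_1,\theta_2)$ and $(\theta_3,\nu)$, gives the signature.

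We claim that
\begin{equation}\label{eqn-2.c}
d\Theta+A\Theta-\Theta A=Z\Theta\quad\text{and}\quad\Theta Z\Theta^{-1}=Z\,.
\end{equation}
The second identity is immediate. The first is clear in the first two components, and in the third where $|s_1|\ge\frac12$. Where $|s_1|<\frac12$, write $\Theta_3=\cos f_3+u\sin f_3$. From $u^2=-1$ and $du\,u=-u\,du$ we get $[u\,du,u]=2\,du$. Hence
$$d\Theta_3=u\,df_3\,\Theta_3+\sin f_3\,du\quad\text{and}\quad[A_3,\Theta_3]=-\sin f_3\,du,$$
which proves the claim.

The function $\theta_a$ is the momentum of the vector field $(Y_a,-A(Y_a)q)$. By (\ref{eqn-2.c}), $\phi_2$ sends the value of this field at $(b,q)$ to
$$\big(Y_a,\ \{d\Theta(Y_a)-\Theta A(Y_a)\}q\big)=\big(Y_a,\ \{Z(Y_a)-A(Y_a)\}\Theta q\big)\,.$$
Pulling a covector back by $\phi_2$ therefore replaces $\theta_a$ by $\theta_a+\mu_a$. It replaces $\nu$ by $\Theta^{-1}\nu\Theta$, so it leaves $|\nu|$ and the $\mu_a$ unchanged. Since $\mu_3=0$, it leaves $\HH_2$ unchanged.
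\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-1.5} (1)]
The term $|\nu|^2-|m|^2$ is the sum of the squares of the remaining components of $\nu$, and these occur nowhere else. So it suffices to show that the rest of $\HH_3$ is non-degenerate of index $n$ in the variables $(p,e,m)$.

Suppose that $\rho\le4$. Then $\mu_j=m_j'-(\partial_{x_j}\sigma_1)v$, so we may use $\mu$ as a coordinate in place of $m'$. The first sum in $\HH_3$ is neutral of index $r$. The form $h$ involves neither $p$ nor $m'$. It is the sum of $\frac12|m'''|^2$ and of $d$ binary forms with matrices
$$\frac12\begin{pmatrix}\epsilon_a\cos\vartheta&\sin\vartheta\\ \sin\vartheta&-\epsilon_a\cos\vartheta\end{pmatrix},$$
each of negative determinant. The total index is $r+d=n$.

Suppose that $\rho>4$. Then the form is $\langle\Lambda m,(p,e)\rangle+\kappa(m)$ with $\kappa$ positive definite, and by Lemma \ref{lem-2.1} we need only check that $\Lambda:\RR^{r+d+l}\to T_bB$ is onto. Since $\psi$ is an immersion, $d\Psi$ ranges over $T_b^*B$ as $m'''$ varies. If $\rho\ge7$, this already shows that $\Lambda$ is onto. If $\rho<7$, varying $m'$ produces the span of the $D_j$. Modulo this span, all the $E_a$ are produced by $m''$ if $\sigma_4<1$, and by $m'''$ if $\sigma_4=1$.

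It remains to prove that $\{\HH_3,J\}=0$. The functions $m$ and $|\nu|^2$ commute with everything in $\HH_3$ and $J$, so we treat them as constants. For $\rho<3$, both $J$ and the $\mu_j$ are functions of the commuting quantities $x$ and $v$. For $\rho>2$, they are functions on $B$. In either case $\{\mu_j,J\}=0$, and therefore
$$\{p_{2j-1}\mu_{2j}-p_{2j}\mu_{2j-1},J\}=\mu_{2j-1}\mu_{2j}-\mu_{2j}\mu_{2j-1}=0\,.$$
We check $\{h,J\}=0$ on three open sets which cover $B$.
\begin{itemize}
\item For $\rho<3$, $h$ is $\frac12\sum\epsilon_ae_a^2$ plus a constant. It commutes with $x$, and it commutes with $v$ because $V$ is Killing on $N$.
\item For $2<\rho<6$, $J$ depends only on $x$, and $h$ does not involve $p$.
\item For $\rho>5$, we have $E_aJ=\sigma_6E_a\Psi$. Hence
$$\{h,J\}=\sigma_6\textstyle\sum_a(E_{2a-1}\Psi\,E_{2a}\Psi-E_{2a}\Psi\,E_{2a-1}\Psi)=0\,.\qedhere$$
\end{itemize}
\end{proof}

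\section{Complete manifolds}\label{sect-3}
On a closed manifold, a geodesic extends as long as its momentum stays bounded. As in \cite[Lemma 2.1]{GN04}, we control the variables recursively, one block at a time. Reversing the parameter exchanges past and future, so only the future need be considered.

\begin{lemma}\label{lem-3.1}
Let $\HH$ be the Hamiltonian of a metric $g$ on a closed manifold. Suppose that there are fiberwise quadratic forms $W$ and $Q$ on $T^*M$, with $W$ positive semi-definite and $Q$ positive definite, such that
$$\{\HH,W\}=0\quad\text{and}\quad|\{\HH,Q\}|\le C\sqrt W\,Q\,.$$
Then $\Omega g$ is complete for every smooth function $\Omega>0$.
\end{lemma}

\begin{proof} The Hamiltonian of $\Omega g$ is $\HH/\Omega$. On the level set $\HH/\Omega=c$ we have $d(\HH/\Omega)=\Omega^{-1}d(\HH-c\Omega)$. So its orbits there are orbits of $\HH-c\Omega$, up to a change of time whose derivative is bounded above and below. Along an orbit of $\HH-c\Omega$, the Cauchy--Schwarz inequality gives
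$$|\dot W|\le C'\sqrt W\quad\text{and}\quad|\dot Q|\le C\sqrt W\,Q+C'\sqrt Q\,.$$
The first inequality bounds $W$ on bounded intervals. The second then bounds $Q$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-1.3} (2) and \ref{thm-1.4} (2)]
Let $Q:=\sum\eta_a^2+|\nu|^2$. It commutes with the $\eta_a$ and with the components of $\nu$. Also $|\{c,Q\}|\le C\sqrt Q$ for each smooth function $c(b)$.

For $\HH_1$, take $W:=\eta_3^2+|\nu|^2$. For $\HH_2$, take $W:=|\nu|^2$. In both cases $W$ commutes with the Hamiltonian. Expand the Hamiltonian as a quadratic polynomial in $(\eta,\nu)$ with coefficients depending on $b$. Every term with a non-constant coefficient contains a factor bounded by $\sqrt W$. Hence $|\{\HH_i,Q\}|\le C\sqrt W\,Q$, and Lemma \ref{lem-3.1} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-1.5} (2)]
Consider a geodesic defined on $[0,T)$ with $T<\infty$. The quantities $m$ and $|\nu|$ are constant along it. We must bound $p$ and $e$.

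Where $2\le\rho\le7$, we have $\dot x_{2j-1}=\mu_{2j}$ and $\dot x_{2j}=-\mu_{2j-1}$, and the $\mu_j$ are bounded in terms of $m$. Hence $\min\{\max\{\rho,2\},7\}$ is a Lipschitz function of time and has a limit at $T$. It follows that near time $T$ the geodesic stays in one of the following three regions.

{\it The region $\rho<3$.} Here $\HH_3$ commutes with $v$, so $v$ is constant. The equations $\dot p_j=-\partial_{x_j}\HH_3$ are then linear in $p$ with bounded coefficients, so $p$ is bounded. The function $\sum\epsilon_ae_a^2$ commutes with each $e_a$, because the $E_a$ are Killing on $N$. Therefore
$$\dot e_a=\lambda\{v,e_a\}=\lambda\,p_{[V,E_a]},$$
where $\lambda$ is the coefficient of $v$ in the first sum of $\HH_3$. This coefficient is linear in $p$, hence bounded. So $e$ solves a linear system with bounded coefficients and is bounded.

{\it The region $2<\rho<6$.} Here $\mu=m'$ and $\dot e_a=\{h,e_a\}$. The part of $h$ that is quadratic in $e$ commutes with $e_a$, and the rest is affine in $e$. Hence $|\dot e|\le C(1+|e|)$, and $e$ is bounded. Then $\dot p_j=-\partial_{x_j}h$ is bounded too.

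{\it The region $\rho>5$.} Here $\HH_3$ is affine in $(p,e)$. Hence $|\dot p|+|\dot e|\le C(1+|p|+|e|)$, and $(p,e)$ is bounded.

In every case the geodesic extends past $T$.
\end{proof}

\section{Killing vector fields}\label{sect-4}
We use the notation of Section \ref{sect-1.1}. Let $\mathfrak c$ be the space of conformal vector fields of $(M_1,g_1)$. For $Y\in\mathfrak c$, write $\mathcal L_Yg_1=2\lambda_Yg_1$. Since $\dim M_1\ge3$, the space $\mathfrak c$ is finite dimensional, and an element which vanishes on an open set is zero. Put
$$\mathfrak t:=\operatorname{Span}\{\xi_1,\xi_2\},\qquad U_\pm:=\{\pm s_1>\ffrac12\}\subset M_1,\qquad U:=U_-\cup U_+\,.$$
Each of the sets $U_\pm$ is connected.

\begin{lemma}\label{lem-4.1}
If $Y\in\mathfrak c$ is tangent to the $T^2$-orbits at every point of $U$, then $Y\in\mathfrak t$.
\end{lemma}

\begin{proof} On $U_-$ we have $f_3=0$, and $\Delta:=Y_1f_1\,Y_2f_2-Y_2f_1\,Y_1f_2$ does not vanish. By (\ref{eqn-2.a}), $\operatorname{grad}f_1=\Delta\xi_2$ and $\operatorname{grad}f_2=-\Delta\xi_1$ there. Write $Y=a_1\xi_1+a_2\xi_2$ on $U_-$. As the $\xi_j$ are Killing,
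$$\mathcal L_Yg_1=2\Delta^{-1}(da_2\cdot df_1-da_1\cdot df_2),$$
where the dot is the symmetric product. This tensor has rank at most $4$ and is a multiple of $g_1$, so it vanishes. Since $df_1$ and $df_2$ are independent, there is a function $c$ with $da_1=c\,df_1$ and $da_2=c\,df_2$. Differentiating gives $dc\wedge df_1=dc\wedge df_2=0$, so $c$ is constant.

Let $S$ be the Killing field (\ref{eqn-2.b}). We have shown that $Y-cS$ agrees on $U_-$ with an element of $\mathfrak t$. It therefore agrees with that element everywhere. On $U_+$, the $\xi_3$-component of $cS$ is $c\pi$. The hypothesis forces $c=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-1.3} (3)]
Let $L\subset T^3$ be the subgroup $t_3\in\pi\mathbb Z$, and let $k:=\dim(\mathfrak c/\mathfrak t)$. We choose points $P_1,\dots,P_k\in U$ in distinct $L$-orbits, and covectors $\alpha_j$ at $P_j$ annihilating $\xi_1$ and $\xi_2$, such that the functionals $Y\mapsto\alpha_j(Y)$ form a basis of $(\mathfrak c/\mathfrak t)^*$. This is done inductively. Suppose that $Y\notin\mathfrak t$ is annihilated by the functionals chosen so far. By Lemma \ref{lem-4.1}, $Y$ fails to be tangent to the $T^2$-orbits on a non-empty open subset of $U$. This subset contains a point in a new $L$-orbit, and there we choose a covector with $\alpha(Y)\ne0$.

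The group $L$ acts freely, and the $\alpha_j$ descend to covectors at distinct points of $U/L$. So there is an $L$-invariant smooth function $w$, compactly supported in $U$, with $dw(P_j)=\alpha_j$. The map $\phi_1$ preserves $U$ and preserves each $L$-orbit in $U$. Hence $w\circ\phi_1=w$, and both $T^2$ and $\phi_1$ lie in $I$ for every $t$.

A Killing field $Y$ of $e^{2tw}g_1$ belongs to $\mathfrak c$ and satisfies $tYw+\lambda_Y=0$. Its class therefore lies in the kernel of
$$\mathfrak c/\mathfrak t\to\RR^k,\qquad Y\mapsto\big(t\alpha_j(Y)+\lambda_Y(P_j)\big)_{1\le j\le k}\,.$$
The determinant of this map is a polynomial in $t$ with non-zero leading coefficient. For all but finitely many $t$, it follows that $Y\in\mathfrak t$. This proves (3a).

Let $P$ be a point where $f_3/\pi$ is irrational. No non-trivial power of $\phi_1$ fixes the $q_3$-coordinate of $P$, while $T^2$ fixes it. This proves (3b). Moreover, the orbit of $P$ under the group generated by $T^2$ and $\phi_1$ is dense in $T^3P$. On the other hand, $T^2$ is normal in $I$ and has countable index, so $IP$ is a countable union of $T^2$-orbits. The torus $T^3P$ consists of uncountably many $T^2$-orbits. It thus lies in the closure of $IP$ but not in $IP$. This proves (3c).
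\end{proof}

\section{Homology and entropy}\label{sect-5}

\begin{proof}[Proof of Theorem \ref{thm-1.4} (3)]
Identify $S^3\setminus\{\pm1\}$ with $(0,\pi)\times S^2$ by the exponential map. On $\{|s_1|<\frac12\}$, the map $\Theta_3$ is the product of the diffeomorphism $\zeta:(-\frac12,\frac12)\to(0,\pi)$ and a map of degree $1$ from the $2$-torus to $S^2$. The rest of $S^3$ is sent to $\pm1$. Hence $\Theta_3$ has degree $\pm1$. The maps $\Theta_1$ and $\Theta_2$ are not surjective, so they have degree $0$.

Let $\beta_0,\dots,\beta_3$ be the basis of $H_3(M_2;\mathbb Z)$ given by the four factors. On each set $\{b\}\times(S^3)^3$, the map $\phi_2$ is a translation. Therefore
$$(\phi_2)_*\beta_0=\beta_0\pm\beta_3\quad\text{and}\quad(\phi_2)_*\beta_j=\beta_j\quad\text{for }1\le j\le3\,.$$
This automorphism has infinite order. Isometries in the same component induce the same map on homology, so the powers of $\phi_2$ lie in distinct components. The same reasoning applies to any metric preserved by a diffeomorphism homotopic to $\phi_2$. By Theorem \ref{thm-1.1} (1), such a metric is not analytic.
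\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-1.5} (3)--(4)]
On $O:=\{|x|<1\}\times N\times K$ we have $J=v+\langle x,m'\rangle$. The flow of $X$ fixes $x$, sends $\Gamma\gamma$ to $\Gamma\gamma\exp(tV)$, and multiplies the first $r$ components $q_j$ of $q$ by $e^{\ii tx_j}$. This proves (3).

For (4), take $G=PSL_2(\RR)\times S^1$, with the Killing form on the first factor. Let $\Gamma\subset PSL_2(\RR)$ be the fundamental group of a closed hyperbolic surface $\Sigma$, so that $N=T^1\Sigma\times S^1$. Let $V$ generate the geodesic flow of $\Sigma$. This flow has entropy $1$ with respect to normalized Haar measure on $N$. Here $d=4$, and we take $B=(S^3)^4\subset\RR^{16}$. Then $n=12$, $r=8$ and $l=16$. Thus $M_3=(S^3)^{32}$, and $g_3$ has signature $(12,84)$.

On $O$, the Hamiltonian $\HH_3$ has constant coefficients in $(p,e,\nu)$. The volume measure of $g_3$ on $O$ is therefore a multiple of the product of Lebesgue measure and the Haar measures, and it projects to a multiple of Haar measure on $N$. Entropy does not increase on passing to a factor, and it is affine in the invariant measure. Hence the flow of $X$ has entropy at least
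$$\operatorname{vol}(O)/\operatorname{vol}(M_3)>0$$
with respect to normalized volume. By the variational principle, its topological entropy is positive as well.
\end{proof}

\end{document}
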